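\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Example}[equation]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
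\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fI}{\mathfrak{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\IndCoh}{\mathrm{IndCoh}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Maps}{\mathrm{Maps}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Coherent Springer theory for DAHAs and Coulomb branches]{Coherent Springer theory for double affine Hecke algebras and Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
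We realize the double affine Hecke algebra, for $q$ not a root of unity, as the derived endomorphism algebra of a coherent sheaf on a stack of formal $q$-difference equations with a solution. Its whole derived category of modules thus embeds into ind-coherent sheaves on this stack. The same holds for quantized K-theoretic Coulomb branches with arbitrary gauge group and matter, and, with differential equations in place of difference equations, for their homological counterparts.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper proves a categorical Deligne--Langlands correspondence for the double affine Hecke algebra, together with its analogue for quantized Coulomb branches. For the affine Hecke algebra of a reductive group $G$ the correspondence was established in two steps. Kazhdan and Lusztig \cite{KL} classified the simple modules in terms of pairs consisting of an element of $G$ and an eigenvector for it in $\fg$. Ben-Zvi, Chen, Helm, and Nadler \cite{BCHN} then embedded the entire derived category of modules into ind-coherent sheaves on the stack of such pairs. For the double affine Hecke algebra $\mathbb{H}_{q,t}$, Baranovsky, Evens, and Ginzburg \cite{BEG} conjectured a version of the first step in which the element of $G$ becomes a $q$-difference equation, and Vasserot \cite{Vas} classified the simple objects of category $\cO$. To our knowledge the second step has remained open.

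To describe our solution, let $\cK = \C((z))$ and consider the derived stack
$$ \cM_{q,t} = \big\{ (g,v) \in G_\cK \times \fg_\cK \ : \ v(z) = t \, \mathrm{Ad}_{g(z)} v(qz) \big\} \big/ (G_\cK \times \Gm), $$
where $G_\cK$ acts by $q$-gauge transformations and $\Gm$ rescales $v$. Imposing that $g$ lie in an Iwahori subgroup and $v$ in its pronilpotent Lie algebra gives a stack over $\cM_{q,t}$. The pushforward of its structure sheaf is the coherent Springer sheaf $\cS$. We show that for any connected reductive $G$, any $q$ which is not a root of unity, and any $t \in \C^\times$, the sheaf $\cS$ has no self-extensions in nonzero degrees and
$$ \End(\cS) \cong \mathbb{H}_{q,t}, \qquad \Mod_{\mathbb{H}_{q,t}} \hookrightarrow \IndCoh(\cM_{q,t}) $$
(Theorem \ref{thm:daha}). The source of this embedding is the unbounded derived category of all modules, with no local finiteness condition. The factor $\Gm$ can be omitted when $q$ and $t$ are multiplicatively independent.

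The adjoint representation plays no special role in the proof. Replacing it by any representation $N$, we obtain the same statement for the quantized K-theoretic Coulomb branch of $(G,N)$. Replacing $q$-difference equations by connections, we obtain it for the quantized Coulomb branch of Braverman, Finkelberg, and Nakajima \cite{BFN} (Theorem \ref{thm:main} and Corollary \ref{cor:spherical}). In the latter case the relevant stack is $\Maps(\mathring{D}_{dR}, N/G)$, the moduli of local systems on the punctured disc with a flat section, or a variant with masses and flavor symmetry. Its coherent sheaves form one side of the 3d mirror symmetry conjectures. Hilburn and Raskin \cite{HR} realized modules over the Weyl algebra, which is the quantized Coulomb branch of $(\Gm,\C)$, as sheaves on this stack. They point out that they could overcome its infinite-type singularities only in their abelian setting. Our result extends the regular singular part of their construction to all $G$ and $N$.

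\subsection{Technical overview}

The first task is to say what a coherent sheaf on such a stack $\cM$ is. Before dividing by the loop group, $\cM$ is cut out by infinitely many equations which need not form a regular sequence. An index estimate shows that its derived structure is nonetheless bounded once pole orders are bounded. Hence $\cM$ is the quotient of a reasonable ind-geometric stack by an ind-proper groupoid (Proposition \ref{prop:reasonable}), and we define $\IndCoh(\cM)$ as a colimit over this groupoid.

Morphisms between Springer sheaves are then distributions on a fiber product $Z$ of Steinberg type (Proposition \ref{prop:hom}). The presentation of $Z$ supplied by the definition is poorly suited to computation. However, distributions do not depend on the presentation, even if its terms have unbounded derived structure. We may therefore present $Z$ by fixed-point stacks which are pulled back from finite type.

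In Section \ref{sec:bruhat} we filter these distributions by Schubert cells. Two symmetries remove almost everything. Rotation of derived loops kills the nonzero weights for rotation of the variable $z$. A generic cocharacter in the fundamental alcove then kills all contributions of directions normal to a cell. What remains is one volume form per cell, and we compute the leading term of the difference operator by which it acts on global sections.

In Section \ref{sec:algebras} we show that these leading terms determine the algebra. For the double affine Hecke algebra this is nearly immediate. For general $N$ we must consider the Springer sheaves of several lattices in $N_\cK$ at once.

We do not describe the essential image of the embedding, beyond the fact that it is generated by $\cS$, and we do not treat roots of unity.

\subsection{Relation to earlier work}

Our statements are modeled on those of \cite{BCHN}, which are proved using Hochschild homology and traces of monoidal categories. That approach has recently been extended to other convolution algebras of Chriss--Ginzburg type in \cite{CST}. We work with distributions directly, and so need no K\"unneth or duality theorems in infinite type. Filtering a convolution algebra by Schubert cells and identifying it through a polynomial representation is the method of \cite[Ch. 7]{CG}. It was adapted to the double affine Hecke algebra by Varagnolo and Vasserot \cite{VV}.

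Modules on which the commutative subalgebra of equivariant parameters acts locally finitely have been studied geometrically in \cite{Vas} for the double affine Hecke algebra, and in \cite{Web,HKW,VV2} for Coulomb branches. Our embedding applies to all modules. The wall-crossing argument in Proposition \ref{prop:unique} is the one Webster uses to find generators of his extended category \cite{Web,Web2}.

The main theorem of \cite{HR} is an equivalence which includes connections of every pole order, so for $(\Gm,\C)$ it is stronger than ours. Our definition of $\IndCoh(\cM)$ follows the treatment of loop group quotients in \cite{Ras,HR}. For the foundations we use the ind-geometric stacks of Cautis and Williams \cite{CW}, in particular the functoriality of coherent sheaves and the freedom to change presentations.

Three further ingredients are variants of known results. Lemma \ref{lem:index} is a form of Malgrange's index theorem \cite{Mal}. Lemma \ref{lem:rotation} uses the rotation action on derived loop spaces, as in \cite{BN}. Lemma \ref{lem:weights} is a local version of the quantization theorems of Teleman \cite{Tel} and Halpern-Leistner \cite{HL}. We include proofs in the forms we need.

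\section{Conventions}\label{sec:conv}

The following notation is in force throughout.

\begin{itemize}
\item We work over $\C$. Stacks, fiber products, zero loci, and functors are derived, so $\Hom$, $\End$, and $\Gamma$ are complexes, graded cohomologically. Stacks are convergent, and we view them as functors on truncated connective commutative dg algebras. Quotients are taken in the \'etale topology. We abbreviate ``almost finitely presented'' to afp. We write $\Mod_A$ for the derived category of right $A$-modules.

\item A stack is geometric if it has affine diagonal and a flat cover by an affine scheme, and truncated if this scheme has bounded structure sheaf. An ind-geometric stack is a filtered colimit of truncated geometric stacks along closed immersions. It is reasonable if these can be chosen afp. We use the following results of \cite[\S\S 3.5--3.8, 4.4, 4.5, 5.1]{CW}.
\begin{enumerate}
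\item[(F1)] The category of ind-geometric stacks and ind-closed immersions is the ind-completion of the category of truncated geometric stacks and closed immersions. Its filtered colimits are computed objectwise on truncated algebras. Ind-geometric stacks are closed under fiber products, and any geometric stack is the colimit of its truncations.
\item[(F2)] For $Y$ truncated and geometric let $\Coh(Y) \subset \QCoh(Y)$ consist of the bounded almost perfect objects. This extends to reasonable ind-geometric stacks, preserving filtered colimits along afp ind-closed immersions. It has pushforward along ind-proper afp maps and pullback along maps of finite Tor-dimension, and these satisfy base change. If $g$ and $g \circ f$ are ind-proper and afp, then so is $f$.
\item[(F3)] Quasi-coherent pushforward along a proper map of geometric stacks has finite cohomological dimension and commutes with arbitrary base change.
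\end{enumerate}

\item We fix a connected reductive group $G$ with maximal torus $T$, a finite-dimensional representation $N$, and a torus $F$ acting on $N$ and commuting with $G$. We put $\cO = \C[[z]]$ and $\cK = \C((z))$. We let $I = I^+ \rtimes T \subset G_\cO$ be an Iwahori subgroup, with Lie algebras $\fI^+ \subset \fI$. The derived loop group $G_\cK$ is a classical ind-scheme \cite[\S 9.3]{GR}.

\item We put $\wh F = \Gm \times F$, where $\Gm$ rotates $z$, and $\wh G_\cK = G_\cK \rtimes \wh F$, $\wh I = I \rtimes \wh F$, $\wh T = T \times \wh F$. We write $\Fl = G_\cK/I$ as a union of $\wh I$-stable projective schemes $\Fl_a$, $a \geq 0$, with $\Fl_0$ the base point. These need not be reduced. Their preimages in $G_\cK$ are denoted $G_{\cK,a}$.

\item We treat two cases in parallel. In the \emph{multiplicative case} we fix $\gamma = (q,m) \in \wh F$, and for a character $\chi$ of a torus we put $\ep_\chi = 1 - \chi$. In the \emph{additive case} we fix $\gamma = (1,m) \in \Lie(\wh F)$ and put $\ep_\chi = d\chi$. We also fix a subtorus $F_0 \subset F$ such that
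\begin{equation}\label{eq:nonres}
\ep_\chi(\gamma) \neq 0 \ \text{ for every nontrivial character $\chi$ of $\wh F/F_0$.}
\end{equation}
This implies that $q$ is not a root of unity. If $F_0 = F$ it imposes nothing further, and in particular $m$ is arbitrary.

\item Given a group $H$ surjecting onto $\wh F$, we write $H^\circ$ for the preimage of $F_0$. We write $C_H$ for the preimage of $\gamma$ in $H$ (resp.\ in $\Lie(H)$), on which $H$ acts by conjugation. We put $\bT = C_{\wh T}$ and $\cP = \C[\bT]$, and let $\cQ$ be the fraction field of $\cP$. For a finite-dimensional $\wh T$-module $V$ we let $\ep(V) \in \cP$ be the product of the $\ep_\chi$ over its weights, with multiplicity. It is nonzero if $V^T = 0$.

\item We write $W$ for the extended affine Weyl group, with its Bruhat order. It acts faithfully on $\bT$, so by independence of characters $\cQ \rtimes W$ embeds in the space of linear maps $\cP \to \cQ$.

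\item We fix a real cocharacter $\zeta$ of $F$, and let $\fa$ be the affine space of real cocharacters of $\wh T$ lying over $(1,\zeta)$. We assume that
\begin{equation}\label{eq:generic}
\text{no weight of $N_\cK$ restricts on $\fa$ to zero or to a multiple of a real affine root.}
\end{equation}
The zero loci in $\fa$ of real affine roots and of weights of $N_\cK$ are called root walls and matter walls. For $\eta \in \fa$ on no matter wall, $U_\eta \subset N_\cK$ is the lattice topologically spanned by the weight spaces which are positive on $\eta$. A lattice is \emph{admissible} if it equals $U_\eta$ for some such $\eta$ in the open fundamental alcove. Admissible lattices are $\wh I$-stable.
\end{itemize}

Condition \eqref{eq:generic} holds for generic $\zeta$ as soon as $F$ contains the scalars. We will see in Section \ref{sec:spherical} that it does not restrict the algebras we obtain.

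\section{Stacks of flat sections}\label{sec:stacks}

In this section we define the stack $\cM$ and present it by a groupoid. The main point is that the terms of this groupoid are reasonable (Proposition \ref{prop:reasonable}), so that they have good categories of coherent sheaves.

\subsection{Definitions}

For a stack $X$ we put $\cL X = X \times_{X \times X} X$ in the multiplicative case. In the additive case we put $\cL X = X \times_{TX} X$, where $TX$ is the stack of maps from the dual numbers and both maps are the zero section. Thus $\cL BH$ is $H/H$ or $\Lie(H)/H$. The element $\gamma$ and the inclusion $F_0 \subset \wh F$ define a map $BF_0 \to \cL B\wh F$, and for a stack $X$ over $B \wh F$ we set
$$ X^\gamma := \cL X \times_{\cL B \wh F} BF_0. $$
This construction commutes with fiber products and with the filtered colimits in (F1). For a quotient stack it gives
$$ (R/H)^\gamma \cong \Fix_H(R)/H^\circ, $$
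where $\Fix_H(R)$ is the derived locus of pairs $(c,x) \in C_H \times R$ such that $c$ fixes $x$ (resp.\ vanishes at $x$ as a vector field). If $R$ is a representation, this is the zero locus of $(c,v) \mapsto D_c v$, where $D_c = 1 - c$ (resp.\ $D_c = c$).

\begin{Definition}
The \emph{stack of flat sections} is $\cM := (N_\cK/\wh G_\cK)^\gamma$. For an admissible lattice $U$ we put $Y_U := (U/\wh I)^\gamma$.
\end{Definition}

Explicitly, $\cM = \cX/(G_\cK \times F_0)$, where $\cX = \Fix_{\wh G_\cK}(N_\cK)$ is the space of solutions of
$$ v(z) = m \, g(z) \, v(qz), \qquad \text{resp.} \qquad (z\partial_z + A(z) + m)\, v(z) = 0, $$
with $v \in N_\cK$ and $g \in G_\cK$ (resp.\ $A \in \fg_\cK$). We put $\cM_0 = \cX/\wh I^\circ$ and write
$$ \cM_k \cong (\cX \times \Fl^k)/\wh I^\circ $$
for the terms of the \v{C}ech nerve of $p: \cM_0 \to \cM$. The map $Y_U \to \cM$ factors through $\cM_0$.

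\subsection{Reasonableness}

\begin{Proposition}\label{prop:reasonable}
Each $\cM_k$ is a reasonable ind-geometric stack, and the simplicial maps between them are ind-proper and afp. Each $Y_U$ is a truncated geometric stack, and $Y_U \to \cM_0$ is an afp closed immersion.
\end{Proposition}

\begin{Lemma}\label{lem:index}
Let $E \supset \C$ be a field, $c$ an $E$-point of $C_{\wh G_\cK}$, and $L \subset L'$ lattices in $N \otimes E((z))$ with $D_c L \subset L'$. Then the cokernel of $D_c: L \to L'$ has dimension at most $\dim N + \dim L'/L$.
\end{Lemma}

\begin{proof}
Let $d = \dim N$, which we may assume positive. Let $\vartheta$ be the operator $f(z) \mapsto f(qz)$ (resp.\ $z \partial_z$). Its field of constants is $E$, so $\dim \ker D_c \leq d$. By the cyclic vector lemma (\cite[App.\ B]{HS}, resp.\ \cite[II.1.3]{Del}) there is an $E((z))$-basis in which $D_c = h \circ D'$, where
$$ D'(y_0, \dots, y_{d-1}) = \Big(\vartheta y_0 - y_1, \ \dots, \ \vartheta y_{d-2} - y_{d-1}, \ \vartheta y_{d-1} + \sum a_i y_i\Big). $$
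Here $h = 1$ in the additive case. In the multiplicative case $-h$ is the inverse of the companion matrix, so $\det h = \pm a_0^{-1}$.

Let $\mu$ be the minimum of $0$ and the valuations of the $a_i$. The operator $\vartheta^d + \sum a_i \vartheta^i$ takes $z^j$ to $z^{j + \mu}(r_j + O(z))$, where $r_j$ is a nonzero polynomial evaluated at $q^j$ (resp.\ at $j$). Thus $r_j \neq 0$ for $j \gg 0$, and for $k \gg 0$ this operator is a bijection $z^k E[[z]] \to z^{k+\mu}E[[z]]$. Eliminating $y_1, \dots, y_{d-1}$, we see that $D'$ maps $\Lambda = z^k E[[z]]^d$ bijectively onto $z^k(E[[z]]^{d-1} \oplus z^\mu E[[z]])$.

Hence $D_c$ maps $\Lambda$ bijectively onto a lattice $\Lambda'$ whose relative dimension is $[\Lambda' : \Lambda] = -\mu - \mathrm{val}(\det h) \geq 0$. For large $k$ we have $\Lambda \subset L$ and $\Lambda' \subset L'$, and the kernel and cokernel of $L \to L'$ agree with those of $L/\Lambda \to L'/\Lambda'$. Their dimensions therefore satisfy
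$$ \dim \mathrm{coker} - \dim \ker = \dim L'/L - [\Lambda' : \Lambda] \leq \dim L'/L. \qedhere $$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reasonable}]
Write $C_{\wh G_\cK} = \colim C_a$, where $C_a = G_{\cK,a}\gamma$ (resp.\ $C_a = \gamma + z^{-a}\fI$). These are classical affine schemes, the transition maps are afp closed immersions, and $C_0 = C_{\wh I}$. Consider triples $\beta = (a, L, L')$, where $L \subset L'$ are $\wh I$-stable lattices with $D_c L \subset L'$ over $C_a$. Let $\cX_\beta$ be the zero locus of the resulting map $C_a \times L \to L'$. Then $\cX = \colim \cX_\beta$, and $Y_U = \cX_{(0,U,U)}/\wh I^\circ$.

Each transition map is a composition of base changes of maps of the form $C_a \to C_{a'}$, $L \to L_1$, and $0 \to 0 \times_{L'_1/L'} 0$. So it is an afp closed immersion.

The coordinate ring of $\cX_\beta$ is the colimit over $n$ of the Koszul complexes of the maps $D_c: L/z^nL \to L'/z^nL'$ over $C_a$. Each of these is a direct sum, by polynomial degree, of perfect complexes on $C_a$. Its fiber at a point $c$ is the tensor product of the symmetric algebra on the dual of the kernel and the exterior algebra on the dual of the cokernel. By Lemma \ref{lem:index} the perfect complexes thus have Tor-amplitude in $[-r,0]$, where $r = \dim N + \dim L'/L$. Hence $\cX_\beta$ is $r$-truncated.

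It follows that the stacks $(\cX_\beta \times \Fl_a^k)/\wh I^\circ$ form a reasonable presentation of $\cM_k$, and that the projection $\cM_k \to \cM_0$ is ind-proper and afp. By the symmetry of the \v{C}ech nerve this holds for each of the $k+1$ projections. It then holds for all simplicial maps by (F2).
\end{proof}

\section{Coherent Springer sheaves}\label{sec:sheaves}

We now define ind-coherent sheaves on $\cM$ and the Springer sheaves among them. The result of this section is that morphisms between Springer sheaves are distributions on a fiber product (Proposition \ref{prop:hom}).

\subsection{Definitions}

For a reasonable ind-geometric stack $Y$ we write $\IndCoh(Y)$ for the ind-completion of $\Coh(Y)$. This is the convention of \cite{Ras,HR}. It agrees with that of \cite{CW} when $Y$ is coherent, a condition we will not need. For an ind-proper afp map $f$, the functor $f_*$ preserves compact objects, so it has a continuous right adjoint $f^!$.

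\begin{Definition}
We let $\IndCoh(\cM)$ be the colimit of the presentable categories $\IndCoh(\cM_\bullet)$ under pushforward, or equivalently their limit under $!$-pullback. We write $\Coh(\cM)$ for its compact objects, and $p_*: \IndCoh(\cM_0) \to \IndCoh(\cM)$ for the canonical functor. The \emph{coherent Springer sheaf} of an admissible lattice $U$ is $\cS_U := p_*(\cO_{Y_U})$.
\end{Definition}

The right adjoint $p^!$ is continuous, so $\cS_U \in \Coh(\cM)$. Taking global sections of coherent sheaves on truncated geometric stacks is compatible with pushforward. It therefore defines a continuous functor $\Gamma: \IndCoh(\cM) \to \Mod_\C$ with $\Gamma(\cS_U) \cong \Gamma(Y_U, \cO)$.

\subsection{Distributions}

Fix a truncated geometric stack $Y$. For a geometric stack $Z$, not necessarily truncated, with a proper map $b: Z \to Y$, we put
$$ J(Z) := \Hom_Y(b_* \cO_Z, \cO_Y). $$
This is covariant in $Z$, and it has a pairing $J(Z) \otimes \Gamma(Z,\cO) \to \Gamma(Y,\cO)$.

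\begin{Lemma}\label{lem:presentation}
Let $Z = \colim Z_\alpha$ be a filtered colimit, along closed immersions, of geometric stacks which are proper over $Y$. Then $J(Z) := \colim J(Z_\alpha)$, together with its pairing, depends only on $Z \to Y$.
\end{Lemma}

\begin{proof}
By (F1) the restriction of $J$ to truncated stacks extends uniquely to ind-geometric stacks which are ind-proper over $Y$, so as to preserve filtered colimits along ind-closed immersions. We must check that this extension agrees with $J$ on a geometric stack $Z$, that is, that $\colim_n J(\tau_{\leq n} Z) \cong J(Z)$. The fiber of $\cO_Z \to \cO_{\tau_{\leq n}Z}$ lies in degrees $< -n$. By (F3) and the boundedness of $\cO_Y$, the cone of $J(\tau_{\leq n} Z) \to J(Z)$ then lies in degrees $\geq n - n_0$ for some $n_0$ independent of $n$.
\end{proof}

\subsection{Morphisms of Springer sheaves}

Given admissible lattices $U$ and $U'$, put $Z_{U,U'} = Y_U \times_\cM Y_{U'}$, and let $u$ and $b$ be its projections to $Y_U$ and $Y_{U'}$. Distributions on it are taken relative to $b$.

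\begin{Proposition}\label{prop:hom}
There is an isomorphism $\Hom(\cS_U, \cS_{U'}) \cong J(Z_{U,U'})$. Under it, a distribution $\phi$ acts on global sections by $f \mapsto \phi(u^*f)$.
\end{Proposition}

Write $\cM_1 = (G_\cK \times^I \cX)/\wh I^\circ$, with projections $p_1[g,x] = x$ and $p_2[g,x] = gx$ to $\cM_0$. Let $\cM_{1,a}$ be the locus where $g \in G_{\cK,a}$. The restrictions $p_{1,a}$ and $p_{2,a}$ are fiber bundles whose fibers are the projective schemes $I \backslash G_{\cK,a}$ and $G_{\cK,a}/I$. In particular they are flat and proper.

\begin{Lemma}\label{lem:monad}
For $\cF, \cF' \in \Coh(\cM_0)$ we have
$$ \Hom(p_*\cF, p_*\cF') \cong \colim_a \Hom_{\cM_0}(p_{2,a*}\, p_{1,a}^* \cF, \cF'). $$
A map $\phi$ on the right corresponds to the composition of the unit $p_* \cF \to p_* p_{1,a*} p_{1,a}^* \cF \cong p_* p_{2,a*} p_{1,a}^* \cF$ with $p_*\phi$.
\end{Lemma}

\begin{proof}
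Let $f: \cM_{k+1} \to \cM_k$ forget the zeroth vertex. Bounding the relative position of the first two vertices gives afp closed immersions $i_a$ which exhaust $\cM_{k+1}$, and for which $f_a = f \circ i_a$ is flat, proper, and afp. We claim that for $\cF \in \Coh(\cM_k)$ and $\cG \in \IndCoh(\cM_{k+1})$ the units $\cF \to f_{a*}f_a^*\cF$ induce an isomorphism
\begin{equation}\label{eq:proadjoint}
\colim_a \Hom(i_{a*} f_a^* \cF, \cG) \cong \Hom(\cF, f_* \cG).
\end{equation}
Both sides are continuous in $\cG$, so we may take $\cG$ to be coherent, hence pushed forward from some stage. Morphisms in $\Coh(\cM_{k+1})$ are colimits of morphisms over the stages. Passing to the diagonal of the resulting double colimit, the claim follows from the adjunction between $f_a^*$ and $f_{a*}$.

Now let $h: \cM_l \to \cM_k$ be a simplicial map, and let $f'$, $h'$, $i'_a$, $f'_a$ be defined by base change. For $\cF \in \Coh(\cM_l)$, \eqref{eq:proadjoint} and flat base change give
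\begin{align*}
\Hom(\cF, f'_* h'^! \cG) &\cong \colim_a \Hom(h'_* i'_{a*} f'^*_a \cF, \cG) \\
&\cong \colim_a \Hom(i_{a*} f_a^* h_* \cF, \cG) \cong \Hom(\cF, h^! f_* \cG).
\end{align*}
Thus the Beck--Chevalley map $f'_* h'^! \to h^! f_*$ is an isomorphism. By \cite[Thm.\ 4.7.5.2]{HA}, a cosimplicial category with this property for all $h$ has the same property for the square formed with its limit. That is, $p_{1*} p_2^! \cong p^! p_*$. The lemma follows by taking $\cG = p_2^! \cF'$ in \eqref{eq:proadjoint}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
Let $Y_{U,a}$ be the base change of $Y_U$ along $p_{1,a}$. It is truncated and geometric, and $p_2$ maps it properly to $\cM_{0,\beta} = \cX_\beta/\wh I^\circ$ for all large $\beta$. By Lemma \ref{lem:monad} and (F2),
$$ \Hom(\cS_U, \cS_{U'}) \cong \colim_{a,\beta} \Hom_{\cM_{0,\beta}}(p_{2*}\cO_{Y_{U,a}}, \cO_{Y_{U'}}). $$
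By adjunction and (F3), the term indexed by $(a,\beta)$ is $J(Y_{U,a} \times_{\cM_{0,\beta}} Y_{U'})$. The colimit of these fiber products is $Z_{U,U'}$, so the isomorphism follows from Lemma \ref{lem:presentation}. The action on global sections follows from the last sentence of Lemma \ref{lem:monad}, since the unit acts by pulling back functions.
\end{proof}

\section{The Bruhat filtration}\label{sec:bruhat}

In this section we compute $\Hom(\cS_U, \cS_{U'})$ as a module over $\cP$, together with the leading terms of its action on global sections (Proposition \ref{prop:triangular}). We reduce to a finite-dimensional statement, which we then prove one Schubert cell at a time.

\subsection{Triangular modules}

For admissible lattices $U$, $U'$ and $w \in W$ put
$$ \kappa_w(U,U') := \frac{\ep\big(U'/(U' \cap wU)\big)}{\ep\big(\fI/(\fI \cap w\fI)\big)} \in \cQ. $$
This is nonzero, because $U'$ and $wU$ have the same $T$-fixed part.

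\begin{Definition}
Let $\Sigma \subset W$ be a lower set. A left $\cP$-submodule of $\cQ \rtimes W$ is \emph{$(U,U')$-triangular on $\Sigma$} if it has a basis $(\phi_w)_{w \in \Sigma}$ with
\begin{equation}\label{eq:leading}
\phi_w \in \kappa_w(U,U')\, w + \sum_{y < w} \cQ\, y.
\end{equation}
We omit $\Sigma$ when $\Sigma = W$.
\end{Definition}

In a triangular module, any family of elements of the form \eqref{eq:leading} which is indexed by a lower set $\Sigma' \subset \Sigma$ is a basis of the submodule supported on $\Sigma'$.

\begin{Proposition}\label{prop:triangular}
Let $U$ and $U'$ be admissible lattices. Then $\Gamma(\cS_U) \cong \cP$. The complex $\Hom(\cS_U, \cS_{U'})$ is concentrated in degree zero, and $\Gamma$ identifies it with a $(U,U')$-triangular submodule of $\cQ \rtimes W$.
\end{Proposition}

For the rest of the section write $U' = U_\eta$ with $\eta$ in the open fundamental alcove. A weight of $\wh T$ is called positive or negative according to its value on $\eta$. Thus $\fI^+$ and $U'$ have positive weights, while $\fg_\cK/\fI$ and $N_\cK/U'$ have negative weights. The weights of a complex are those of its cohomology.

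\subsection{Finite-dimensional models}

Since $(-)^\gamma$ commutes with fiber products,
$$ Z_{U,U'} \cong (\cR_{U,U'}/\wh I)^\gamma, \qquad \cR_{U,U'} := U' \times_{N_\cK} (G_\cK \times^I U). $$
Let $X = \Fl_a$, and let $L$ be an $\wh I$-stable lattice containing $U'$ and the family of lattices $gU$, $g \in X$. Let $\cE$ be the vector bundle on $X$ with fibers $L/gU$, and $\cR_{a,L} \subset X \times U'$ the zero locus of its section $(g,v) \mapsto v \bmod gU$. Then $\cR_{U,U'} = \colim \cR_{a,L}$. By Lemma \ref{lem:presentation},
\begin{equation}\label{eq:newpres}
J(Z_{U,U'}) \cong \colim_{a,L} J(Z_{a,L}), \qquad Z_{a,L} := (\cR_{a,L}/\wh I)^\gamma.
\end{equation}
Note that $Z_{a,L}$ need not be truncated, since $X$ may be singular.

Choose $n$ so that $z^n U'$ lies in the whole family $gU$. Put $V = U'/z^nU'$, and let $R \subset X \times V$ be the zero locus of the same section. Let $H = H^+ \rtimes \wh T$ be the quotient of $\wh I$ by a congruence subgroup which acts trivially on $V$, $X$, $\cE$, and the restriction to $X$ of the $\wh T$-torsor $\wh G_\cK/I^+ \to \Fl$. Then $Z_{a,L} \to Y_{U'}$ is a base change of the proper map
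$$ b: Z_H := (R/H)^\gamma \longrightarrow Y_H := (V/H)^\gamma $$
of stacks almost of finite type. The torsor gives a map $R/H \to B\wh T$, hence a map $u: Z_H \to \bT$ compatible with the projection $u$ of Proposition \ref{prop:hom}. We now drop the subscript from $\Fix_H$.

\begin{Proposition}\label{prop:finite}
We have $\Gamma(Y_H,\cO) \cong \cP$. The complex $J(Z_H)$, taken relative to $Y_H$, is concentrated in degree zero. The map $\phi \mapsto \phi \circ u^*$ identifies it with a submodule of $\cQ \rtimes W$ which is $(U,U')$-triangular on the set of $w$ lying in $X$.
\end{Proposition}

The proof occupies the next three subsections. We use ordinary Grothendieck duality for derived schemes almost of finite type, and write $\omega = b^! \cO_{\Fix(V)}$. This is a bounded below, $H$-equivariant complex on $\Fix(R)$.

\subsection{Rotation of loops}

\begin{Lemma}\label{lem:rotation}
The complexes $J(Z_H)$ and $\Gamma(Y_H,\cO)$ are the derived $H$-invariants of $\Gamma(\Fix(R), \omega)$ and $\Gamma(\Fix(V), \cO)$, respectively.
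\end{Lemma}

\begin{proof}
By duality the statement holds with $H^\circ$ in place of $H$. Since $b_*\cO$ is almost perfect, we have
$$ J(Z_H) \cong \bigoplus_\chi \Hom_{\Fix(V)/H}(b_*\cO, \cO \otimes \chi), $$
summed over the characters of $H/H^\circ = \wh F/F_0$. We must show that only the trivial character contributes.

On Artin stacks almost of finite type, $\cL$ is the functor of maps from $B\Z$ (resp.\ from the classifying stack of the formal additive group, see \cite[\S 4.2]{Mun}). This classifying stack is a group, and it acts on $\cL(-)$ functorially. The action passes to $\Fix(R)/H$ and $\Fix(V)/H$, which are the base changes of $\cL(R/H)$ and $\cL(V/H)$ along the equivariant map $\gamma: B\wh F \to \cL B \wh F$.

The generator of $\Z$ (resp.\ of the Lie algebra) thus gives an endomorphism $\theta$ of the identity functor of $\QCoh$ on these stacks. It commutes with pullback along equivariant maps, and so by adjunction with pushforward. Hence $\theta$ acts on $b_*\cO$ by $1$ (resp.\ $0$), and on $\cO \otimes \chi$ by $\chi(\gamma)$ (resp.\ $d\chi(\gamma)$). By naturality the scalar $\ep_\chi(\gamma)$ annihilates the cohomology of the $\chi$-th summand, which therefore vanishes for nontrivial $\chi$ by \eqref{eq:nonres}. The same argument applies with $b$ replaced by the identity.
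\end{proof}

\subsection{Weights of local cohomology}

If $M$ is a bounded below complex of $H$-modules with nonpositive weights, then
\begin{equation}\label{eq:invariants}
M^H \cong M^{\wh T},
\end{equation}
where the invariants are derived. Indeed, the cohomology of $H^+$ is computed by the Chevalley--Eilenberg complex, and $\Lie(H^+)^*$ has negative weights. To apply this we need the following bound.

\begin{Lemma}\label{lem:weights}
Let $A \to A'$ be a $\wh T$-equivariant map of connective dg algebras almost of finite type, which is surjective on $H^0$ with kernel $\mathfrak{j}$. Suppose that $A'$ has nonpositive weights, that its part of weight zero for $\eta$ is $\cP$, and that $\LL_{A'/A} \otimes_{A'} \cP$ has positive weights. Let $M$ be a bounded below equivariant $A$-module such that $\Hom_A(A',M)$ has nonpositive weights. Then the cone of the map $\Hom_A(A',M) \to \Gamma_{\mathfrak j}(M)$ to local cohomology has negative weights.
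\end{Lemma}

\begin{proof}
We may replace $M$ by $\Gamma_{\mathfrak j}(M)$. Let $Q$ be the fiber of $A \to A'$, which is connective and almost perfect. Put $P = A' \otimes_A Q$ and $M_k = \Hom_A(Q^{\otimes k}, M)$. The cone in the statement is $M_1$, and the fiber of $M_k \to M_{k+1}$ is
\begin{equation}\label{eq:layers}
\Hom_{A'}\big(P^{\otimes k}, \Hom_A(A',M)\big).
\end{equation}

We first show that $M_\infty = \colim M_k$ vanishes. The $M_k$ are uniformly bounded below and have $\mathfrak j$-power torsion cohomology. The map $A' \otimes_A Q \to A'$ is null, since $A' \to A' \otimes_A A'$ has a retraction. Hence $\Hom_A(A', M_\infty) \cong \colim \Hom_A(A', M_k) = 0$. If $M_\infty$ were nonzero, its lowest cohomology group would contain a nonzero element killed by $\mathfrak j$, contradicting this.

It now suffices to show that \eqref{eq:layers} has negative weights for $k \geq 1$. The algebra $\cP \otimes_A A'$ has an equivariant semifree model over $\cP$ with generators in degrees $\leq -1$. Let $\mathfrak m$ be its augmentation ideal. Then $\mathfrak m^j$ lies in degrees $\leq -j$, and $\mathfrak m^j/\mathfrak m^{j+1} \cong \mathrm{Sym}^j(\LL_{A'/A} \otimes_{A'} \cP)$. So $P \otimes_{A'} \cP \cong \mathfrak m[-1]$ has positive weights. By the graded Nakayama lemma, $P$ then has a resolution by free $A'$-modules with finitely many generators in each degree, all of positive weight. The same is true of $P^{\otimes k}$ for $k \geq 1$, and the claim follows.
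\end{proof}

\subsection{Strata}

Let $X_w \subset X$ be a Schubert cell. Let $R_w \subset X_w \times V$ be the classical vector subbundle whose fiber at $g$ is $(U' \cap gU)/z^nU'$. The map $R_w \to R$ is an immersion whose image is the preimage of $X_w$.

An equivariant vector bundle on $X_w$ is $\wh T$-equivariantly trivial, so $R_w$ is a representation of $\wh T$ with positive weights and origin $(w,0)$. Thus $\Fix(R_w)$ is affine, and its coordinate ring is a Koszul complex with nonpositive weights and weight zero part $\cP$. The same holds for $\Fix(V)$. We write $b_w: \Fix(R_w) \to \Fix(V)$ for the restriction of $b$.

\begin{Lemma}\label{lem:conormal}
The fiber of $\LL_{R_w/R}$ at $(w,0)$ has positive weights. So does the restriction of $\LL_{\Fix(R_w)/\Fix(R)}$ to $\bT \times \{(w,0)\}$.
\end{Lemma}

\begin{proof}
Factor $R_w \to R$ through $R \times_X X_w$. The latter is the zero locus of a bundle map $V \to \cE$ of constant rank over $X_w$. So the cotangent complex of the first factor has fiber $(L/(U' + wU))^*[2]$, whose weights are positive.

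The second factor contributes the fiber of $\LL_{X_w/X}$ at $w$. Lift homogeneous coordinates on $X_w$ to homogeneous functions near $w$ in $X$, and let $S$ be their classical zero locus. Since $X_w$ is an $H^+$-orbit, the implicit function theorem identifies the formal neighborhood of $w$ in $X$, equivariantly for $\wh T$, with the product of those in $X_w$ and in $S$. The fiber in question is therefore $\LL_{\{w\}/S}$. The tangent space of $S$ embeds in $\fg_\cK/(\fI + w\fI)$, so its completed local ring is generated in positive weights. An equivariant Tate resolution then shows that $\LL_{\{w\}/S}$ has positive weights.

The second claim follows from the first. Indeed, by the definition of $\Fix$ as a fiber product, the restricted complex is a finite extension of shifts of $\cP \otimes \LL_{R_w/R}|_{(w,0)}$.
\end{proof}

\begin{Lemma}\label{lem:volume}
The complex $b_w^! \cO$ is freely generated by a $\wh T$-invariant section $\vol_w$ of degree zero. Over a dense open subset of $\bT$ the map $b_w$ is an isomorphism, and there the trace of $\vol_w$ is $\kappa_w(U,U')$.
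\end{Lemma}

\begin{proof}
We factor $b_w$ as $\Fix(R_w) \xrightarrow{i} \Fix(X_w \times V) \xrightarrow{\pi} \Fix(V)$ and treat the factors separately.

The map $\pi$ is the base change of $\pi_0: \Fix(X_w) \to C_H$ along a map of finite Tor-dimension. If $H_w$ is the stabilizer of $w$, then $\Fix(X_w) = H \times^{H_w} C_{H_w}$ is smooth of the same dimension as $C_H$. Order homogeneous coordinates on $X_w$ by weight. The equations of $\Fix(X_w)$ in $C_H \times X_w$ are then triangular, and up to units the diagonal coefficients are the $\ep_\chi$ for the weights $\chi$ of $\fI/(\fI \cap w\fI)$. So up to a unit the Jacobian of $\pi_0$ is $\Delta = \ep(\fI/(\fI \cap w\fI))$, and $\pi_0$ is an isomorphism where $\Delta \neq 0$. The Jacobian section of the relative canonical bundle $\pi_0^! \cO$ has trace $1$ there. Dividing it by $\Delta$ gives an invariant generator with trace $\Delta^{-1}$.

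Let $\cV$ be the quotient bundle $(X_w \times V)/R_w$. The map $i$ is the base change of the zero section $i_0: \Fix(X_w) \to \Fix(\cV)$ along a quasi-smooth map. Let $\cV'$ be the total space of the pullback of $\cV$ to $\Fix(X_w)$, and let $v$ be its tautological section. Then $\Fix(\cV) \subset \cV'$ is the zero locus of $D_c v$, and $i_0$ corresponds to the map of Koszul complexes $K(D_c v) \to K(v)$ given by the exterior powers of the transpose of $D_c$.

Apply $\Hom_{\cV'}(-,\cO)$ and use the self-duality of Koszul complexes. We obtain a map $K(v) \to K(D_c v)$ whose degree zero component is $\det D_c$, and by duality this is the trace $i_{0*} i_0^! \cO \to \cO$. So $i_0^!\cO$ has an invariant generator with trace $\det D_c = \ep(U'/(U' \cap wU))$, and $i_0$ is an isomorphism where this function is nonzero. We take $\vol_w$ to be the product of the two generators.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
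The first claim follows from Lemma \ref{lem:rotation} and \eqref{eq:invariants}.

For a lower set $\Sigma$ of cells of $X$, let $J_\Sigma$ be the derived $H$-invariants of the sections of $\omega$ supported over these cells. By Lemma \ref{lem:rotation} this is $J(Z_H)$ when $\Sigma$ contains all cells. If $w \in \Sigma$ is maximal, the cone of $J_{\Sigma \smallsetminus w} \to J_\Sigma$ is $M_w^H$, where $M_w$ is the local cohomology of $\omega$ along $\Fix(R_w)$.

As a $\wh T$-module, $M_w$ can be computed over a $\wh T$-stable affine open subset of $X$ which contains $X_w$ as a closed subset, for example the translate by $w$ of the big cell. Let $A$ be the coordinate ring of the preimage of this open set in $\Fix(R)$, let $M$ be the sections of $\omega$ there, and let $A'$ be the coordinate ring of $\Fix(R_w)$. By Lemma \ref{lem:volume} we have $\Hom_A(A',M) = A' \cdot \vol_w$. By Lemmas \ref{lem:conormal} and \ref{lem:weights}, $M_w$ then has nonpositive weights, and its $\wh T$-invariants are $\cP \cdot \vol_w$. Hence $M_w^H = \cP \cdot \vol_w$ by \eqref{eq:invariants}. By induction each $J_\Sigma$ is concentrated in degree zero and free over $\cP$, with a basis of lifts $\phi_w \in J_{\leq w}$ of the $\vol_w$.

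Now restrict to a dense affine open subset of $\bT$ over which every $b_y$ is an isomorphism and every $\kappa_y(U,U')$ is a unit. There each $\Fix(R_y) \to \Fix(R)$ is a section of $b$, and restriction of functions along it is a distribution $\iota_y \in J_{\leq y}$. By Lemma \ref{lem:volume} its class in $M_y^H$ is $\kappa_y(U,U')^{-1} \vol_y$. Thus
$$ \phi_w \in \kappa_w(U,U')\, \iota_w + \sum_{y < w} \cQ \, \iota_y. $$
The restriction of $X/H \to B\wh T$ to $X_y/H = BH_y$ is induced by the projection $H_y \to \wh T$ followed by $y^{-1}$. Hence $\iota_y(u^*f) = y(f)$ for $f \in \cP$, and $\phi_w \circ u^*$ has the form \eqref{eq:leading}. These operators are linearly independent, so $\phi \mapsto \phi \circ u^*$ is injective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:triangular}]
Fix $(a,L)$ and let $n$ and $H$ grow. The coordinate rings of $\Fix_{\wh I}(U')$ and $\wh I^\circ$ are the colimits of those of $\Fix_H(V)$ and $H^\circ$. The argument of Proposition \ref{prop:reasonable} shows that all of these lie in degrees $\geq -\dim N$. Let $\cF$ be an almost perfect complex on one of the $Y_H$. Denoting its pullbacks by the same letter, we have
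$$ \Hom_{Y_{U'}}(\cF, \cO) \cong \colim_{n,H} \Hom_{Y_H}(\cF,\cO). $$
Indeed, this holds on each term of the bar construction because $\cF$ is almost perfect, and totalization commutes with uniformly bounded below filtered colimits.

Taking $\cF = \cO$ gives $\Gamma(\cS_{U'}) \cong \cP$, and likewise for $U$. Taking $\cF = b_* \cO_{Z_H}$ and using (F3) gives $J(Z_{a,L}) \cong \colim J(Z_H)$.

Together with \eqref{eq:newpres} and Proposition \ref{prop:hom}, this expresses $\Hom(\cS_U, \cS_{U'})$ as an iterated filtered colimit of the modules $J(Z_H)$, compatibly with their actions on $\cP$. By Proposition \ref{prop:finite} it is concentrated in degree zero and acts faithfully. Its image is a directed union of modules which are triangular on lower sets exhausting $W$, hence it is triangular.
\end{proof}

\section{Endomorphism algebras}\label{sec:algebras}

It remains to identify the algebras of difference operators produced by Proposition \ref{prop:triangular}. We do this first for the double affine Hecke algebra (Theorem \ref{thm:daha}) and then in general (Theorem \ref{thm:main}).

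Two remarks will be used in both cases. First, suppose $\cS$ is a compact object and $\End(\cS)$ is an ordinary algebra $\cA$. Then $- \otimes_\cA \cS$ is a fully faithful functor on $\Mod_\cA$, and it takes perfect complexes to compact objects. Second, suppose $E$ is a $(U,U)$-triangular module whose elements preserve $\cP$, and $s$ is a simple reflection. Then $\phi_e = 1$ and $\phi_s(1) \in \cP$, so
\begin{equation}\label{eq:demazure}
\kappa_s(U,U)\,(s - 1) = \phi_s - \phi_s(1)\phi_e \in E.
\end{equation}

\subsection{The double affine Hecke algebra}

Work in the multiplicative case with $N = \fg$, with $F = \Gm$ acting by scalars, and with $m = t$. If $\zeta$ is small and negative, then \eqref{eq:generic} holds and $U = \fI^+$ is admissible. For an affine root $\beta$ write $e^\beta \in \cP = \C[T]$ for the corresponding function, the basic imaginary root being sent to $q$.

Let $\mathbb{H}_{q,t}$ be the double affine Hecke algebra attached to the lattices $X^*(T)$ and $X_*(T)$. As $q$ is not a root of unity, its polynomial representation is faithful \cite[\S 3.2]{Che}. We identify it with its image, which is generated by $\cP$, the elements of $W$ of length zero, and the Demazure--Lusztig operators
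$$ T_s = t + \frac{1 - t e^{\alpha_s}}{1 - e^{\alpha_s}}\,(s-1) $$
of the simple affine reflections $s$.

\begin{Theorem}\label{thm:daha}
Let $G$ be connected and reductive, let $q \in \C^\times$ not be a root of unity, and let $t \in \C^\times$. Take $F_0 = \Gm$, or, if $q$ and $t$ are multiplicatively independent, optionally $F_0 = 1$. Then $\End(\cS_{\fI^+})$ is concentrated in degree zero and isomorphic to $\mathbb{H}_{q,t}$, and $\Gamma(\cS_{\fI^+})$ is the polynomial representation. The resulting functor
$$ \Mod_{\mathbb{H}_{q,t}} \to \IndCoh(\cM) $$
is fully faithful and takes perfect complexes to $\Coh(\cM)$.
\end{Theorem}

\begin{proof}
Condition \eqref{eq:nonres} holds for either choice of $F_0$. By Proposition \ref{prop:triangular}, $\End(\cS_{\fI^+})$ is a triangular algebra $E$ of operators on $\cP$, with leading coefficients
$$ \kappa_w = \prod_{\beta > 0,\ w^{-1}\beta < 0} \frac{1 - te^\beta}{1 - e^\beta}. $$
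It contains $\cP$ and the elements of length zero, and it contains each $T_s$ by \eqref{eq:demazure}. So $\mathbb{H}_{q,t} \subset E$. The product of the generators along a reduced expression for $w$ has the form \eqref{eq:leading}. These products are therefore a basis of $E$, and $E = \mathbb{H}_{q,t}$.
\end{proof}

In the additive case the same proof applies to the operators $1 + \frac{\alpha_s + m}{\alpha_s}(s-1)$, and gives the trigonometric double affine Hecke algebra.

\subsection{Coulomb branches}

For general $N$ the endomorphism algebra need not be generated by operators of length at most one, and we use all admissible lattices together.

Let $\cA(U,U')$ be the complexified $\wh I$-equivariant K-group (resp.\ Borel--Moore homology) of $\cR_{U,U'}$, with the parameters of $\wh F$ specialized at $\gamma$. Convolution makes these the morphism spaces of a category, which acts on $\cP$ by pullback and pushforward. For these constructions see \cite[\S\S 2--3]{BFN} and \cite[\S 3]{Web} in homology, and \cite[\S 2]{VV} and \cite[\S 8]{FT} for the K-theoretic formalism. The algebra $\cA(U,U)$ is the quantized \emph{Iwahori Coulomb branch algebra} of $U$, with masses $m$ and quantization parameter $q$ (resp.\ $\hbar = 1$).

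\begin{Theorem}\label{thm:main}
Assume \eqref{eq:nonres} and \eqref{eq:generic}. For admissible lattices $U$ and $U'$, the complex $\Hom(\cS_U, \cS_{U'})$ is concentrated in degree zero and isomorphic to $\cA(U,U')$. These isomorphisms take composition to convolution and are compatible with the actions on $\cP$. In particular,
$$ - \otimes_{\cA(U,U)} \cS_U: \ \Mod_{\cA(U,U)} \to \IndCoh(\cM) $$
is fully faithful and takes perfect complexes to $\Coh(\cM)$.
\end{Theorem}

\begin{Proposition}\label{prop:unique}
There is at most one family of $(U,U')$-triangular modules $E(U,U')$, indexed by pairs of admissible lattices, whose elements preserve $\cP$ and which satisfies $E(U',U'')\,E(U,U') \subset E(U,U'')$.
\end{Proposition}

\begin{proof}
It suffices to construct, for all $U$, $U'$, and $w$, an operator of the form \eqref{eq:leading} which lies in $E(U,U')$ for every such family. Write $U = U_\eta$ and $U' = U_{\eta'}$ with $\eta$, $\eta'$ in the fundamental alcove. After perturbing $\eta'$, the segment from $\eta'$ to $w\eta$ crosses walls one at a time. Choose points $\eta' = \xi_0, \xi_1, \dots, \xi_r = w\eta$ on it, with exactly one wall between consecutive points. Write $\xi_j = w_j \eta_j$, with $w_j$ in the non-extended affine Weyl group and $\eta_j$ in the fundamental alcove, and put $U_j = U_{\eta_j}$. We define operators $\psi_j \in E(U_j, U_{j-1})$ as follows.

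If the $j$th wall is a matter wall, then by \eqref{eq:generic} it is not a root wall, and $w_j = w_{j-1}$. We take $\psi_j = \kappa_e(U_j, U_{j-1})$, which is the basis element $\phi_e$.

If it is a root wall, then $w_j = w_{j-1}s$ for a simple reflection $s$. The image of the crossing point under $w_{j-1}^{-1}$ is fixed by $s$ and lies on no matter wall. Hence $U_j = U_{j-1} = sU_j$, and $\kappa_s(U_j,U_j) = \ep_{\alpha_s}^{-1}$. We take $\psi_j = \ep_{\alpha_s}^{-1}(s-1)$, which lies in $E(U_j,U_j)$ by \eqref{eq:demazure}.

Finally, $\tau = w_r^{-1}w$ has length zero and $U_r = \tau U$, so $\tau = \phi_\tau \in E(U,U_r)$. Consider the product $\psi_1 \cdots \psi_r \tau \in E(U,U')$. The segment crosses each wall at most once, so the reflections which occur, followed by $\tau$, form a reduced expression for $w$. The product is therefore supported on $\{y \leq w\}$. The coefficient of $w$ has a factor $\ep_\chi$ for each weight $\chi$ of $N_\cK$ with $\chi(\eta') > 0 > \chi(w\eta)$, and a factor $\ep_\beta^{-1}$ for each affine root $\beta$ with the same property. Thus it equals $\kappa_w(U,U')$.
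\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:triangular} the modules $\Hom(\cS_U,\cS_{U'})$ form a family as in Proposition \ref{prop:unique}. So it suffices to recall why the $\cA(U,U')$ do as well.

The finite-dimensional models $R$ are paved by the affine spaces $R_w$. By the cellular fibration lemma \cite[\S 5.5]{CG}, the classes of their closures form a $\cP$-basis of $\cA(U,U')$. By localization to $\wh T$-fixed points, the class of the closure of $R_w$ acts on $\cP$ by a combination of the elements $y \leq w$, whose denominators are products of the $\ep_\beta$ for real affine roots $\beta$. This closure is smooth at $(w,0)$. So up to a unit, the coefficient of $w$ is the ratio of the Euler classes of $V$ and of the tangent space of $R_w$, which specializes to $\kappa_w(U,U')$. Thus $\cA(U,U')$ acts faithfully on $\cP$, and its image is $(U,U')$-triangular.
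\end{proof}

\subsection{The spherical case}\label{sec:spherical}

Suppose some cocharacter $\nu$ of $Z(G) \times F$ acts on $N$ with strictly positive weights. Let $\zeta$ be the $F$-component of $r\nu$, for a small irrational $r > 0$. Then \eqref{eq:generic} holds. Indeed, a weight of $N_\cK$ is either nontrivial on the connected center of $G$, or has irrational constant term on $\fa$. Moreover $N_\cO$ is admissible: it equals $U_\eta$, where $\eta$ is the sum of the loop rotation cocharacter, $r\nu$, and a much smaller regular dominant cocharacter.

Such a $\nu$ can always be arranged by adjoining the scalars to both $F$ and $F_0$, with trivial mass. This preserves \eqref{eq:nonres} and does not change the Coulomb branch algebras.

\begin{Corollary}\label{cor:spherical}
In this situation let $\cA^{sph}$ be the quantized K-theoretic (resp.\ homological) Coulomb branch algebra of $(G,N)$, specialized at $\gamma$. Then $\cS_{N_\cO}$ has a direct summand whose derived endomorphism algebra is $\cA^{sph}$. Hence $\Mod_{\cA^{sph}}$ embeds fully faithfully in $\IndCoh(\cM)$.
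\end{Corollary}

\begin{proof}
We have $\cA^{sph} \cong e\, \cA(N_\cO,N_\cO)\, e$, where $e$ is the symmetrizing idempotent supported over $G_\cO/I$. For homology see \cite[\S 3]{Web}. In K-theory $e$ is the class of the structure sheaf of $G_\cO/I \times N_\cO$, and the identity follows in the same way from the projection formula for flag bundles. By Theorem \ref{thm:main} we may take the summand of $\cS_{N_\cO}$ cut out by $e$.
\end{proof}

\begin{Example}
Let $(G,N)$ come from a framed quiver without oriented cycles, with framing maps pointing into the gauge nodes. Then $\nu$ can be found in $Z(G)$. In the additive case with zero masses we may take $F$ trivial, and Corollary \ref{cor:spherical} becomes a full embedding
$$ \Mod_{\cA^{sph}} \hookrightarrow \IndCoh\big(\Maps(\mathring{D}_{dR}, N/G)\big). $$
For $(\Gm,\C)$ the algebra is the Weyl algebra, as in \cite{HR}. For quivers of type ADE the algebras which arise, once masses are allowed, include the truncated shifted Yangians with dominant shift \cite[App.\ B]{BFN2}.
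\end{Example}

\begin{Remark}
Condition \eqref{eq:nonres} cannot be dropped. Take $G$ and $F_0$ trivial, $N = \C$, $F = \Gm$, and trivial mass. Then $\cM = Y_{N_\cO}$ is the derived zero locus of the zero function on $\mathbb{A}^1$. So $\End(\cS_{N_\cO})$ is freely generated by classes of degrees $0$ and $-1$, while the Coulomb branch algebra is $\C$. This is why we divide by $F_0$ at resonant masses.
\end{Remark}

\end{document}
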